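\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\tr}{\operatorname{tr}}

\title{The Distribution of a Large Stable Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the sampling distribution of the stable matching in the logit model of Dagsvik (2000) and Menzel (2015), a one-to-one market without transfers for which laws of large numbers, but no limit distribution, have been available. With up to $n$ agents per side and arbitrary bounded systematic utilities, the law of the entire deferred acceptance matching is within $O((\log n)^2/\sqrt n)$ in total variation of an explicit law that weights each matching by a product over its pairs. The expected number of agents with more than one stable partner is bounded. A central limit theorem follows under any equilibrium selection. The surplus estimator based on the large market limit has a bias of the same order as its standard error. When the division of the surplus is known, we remove the bias and show that the corrected estimator is efficient. When the division is unrestricted, valid confidence intervals cannot shrink at the parametric rate, even with one type of agent on each side.
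\end{abstract}

\maketitle

\section{Introduction}

Censuses and administrative records often show who is matched with whom in an entire market. A standard way to learn about preferences from such data is to assume that the matching is stable. The data then consist of one draw of a complicated object: whether two agents match depends on the tastes of everyone else, and several matchings may be stable. To attach a standard error to an estimate, one needs the distribution of that draw. This paper finds it for the benchmark model with non-transferable utility.

In the model, each worker ranks all firms and each firm ranks all workers. Utilities consist of a systematic part and an independent logit shock. Outside options improve with the size of the market, so that a positive fraction of agents remain unmatched. The researcher observes a stable matching and does not know how it was selected.

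Dagsvik (2000) derived the aggregate matching function of this model. Menzel (2015) proved that the matching frequencies of every stable matching converge to it, and that the limit depends on preferences only through the joint surplus of each pair.\footnote{P\k{e}ski (2017) and Ederer (2022) obtain related limits for roommate and many-to-one markets.} Estimation in that work treats the data as a random sample from the limiting market. As Schwartz and Song (2021) stress, this leaves out the common case in which all or much of a finite market is observed. They prove a law of large numbers for that case when one side has strongly correlated preferences. Frequentist inference is available when the number of agents on one side is fixed (Agarwal and Somaini, 2018), or when preferences are homogeneous on both sides (Diamond and Agarwal, 2017) or on one (Kim, Schwartz, Song and Whang, 2019). For one-to-one markets with idiosyncratic tastes on both sides, we know of no limit distribution for an estimator and no efficiency bound.\footnote{Logan, Hoff and Newton (2008) estimate a model of this kind by Bayesian simulation.}

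Our main result approximates the law of the whole matching. The approximating probability of a matching is proportional to a product of weights, one for each matched pair. The weights are those suggested by the limit theory, multiplied by a correction that differs from one by order $n^{-1/2}$. Since there are of order $n$ pairs, the correction shifts matching frequencies by a multiple of their standard deviation. It also depends on how the surplus is divided between the partners, which the limit does not reveal. Parametric-rate inference on the surplus therefore requires information about its division.

The analysis draws on the literature on random stable matchings. We start from the integral formula of Knuth (1976) and Pittel (1989) for the probability that a matching is stable, which Ashlagi, Braverman and Zhao (2023) used to study welfare in logit markets. Mertens (2015) and Mauras (2020) combined such formulas with inclusion-exclusion over rotations. We do not evaluate the resulting integrals. We estimate their ratio at two matchings that differ by one pair, with enough precision that a concentration inequality determines the law.\footnote{Liebenau and Wormald (2024) compare laws through ratios at neighbouring points in graph enumeration.} The same calculation bounds the expected number of agents with several stable partners by a constant. Immorlica and Mahdian (2005) and Ashlagi, Kanoria and Leshno (2017) showed that the fraction of such agents vanishes in other random markets.

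Section 2 presents the model and the main approximation. Section 3 develops inference, Section 4 illustrates the size of the bias, and Section 5 concludes. Appendix A studies the approximating law, Appendix B proves the results of Section 2, and Appendix C proves those of Section 3.

\section{A Matching Market Without Transfers}

\subsection{Baseline model}

There is a set $\mathcal W$ of workers and a set $\mathcal F$ of firms, each with at most $n$ members, where $n\ge2$. Each firm has one position. If worker $i$ and firm $j$ match, they receive
\[
U_{ij}+\varepsilon_{ij}\qquad\text{and}\qquad V_{ij}+\eta_{ij}.
\]
If unmatched, they receive $\frac12\log n+\varepsilon_{i0}$ and $\frac12\log n+\eta_{0j}$.\footnote{Menzel (2015) takes the outside option to be the best of about $\sqrt n$ independent draws. With logit shocks this is the same specification. Any rounding of $\sqrt n$ can be absorbed into $U$ and $V$.}

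\begin{assumption}\label{as:logit}
\textit{The shocks are independent and follow the standard Type I extreme value distribution.}
\end{assumption}

\begin{assumption}\label{as:bound}
\textit{The arrays $U$ and $V$ are non-random, and $U_{ij},V_{ij}\le\bar u$ for a constant $\bar u$.}
\end{assumption}

Both assumptions are maintained throughout. The arrays may depend on $n$ and need not have any structure of types. If they are functions of random covariates, our statements are conditional on those covariates. We write
\[
a_{ij}=e^{U_{ij}},\qquad b_{ij}=e^{V_{ij}},\qquad w_{ij}=a_{ij}b_{ij}.
\]
The letters $C$ and $c$ denote positive constants that depend only on the bounds assumed.

A matching $\mu$ is a set of disjoint worker-firm pairs. The partner of agent $v$ is $\mu(v)$, with $\mu(v)=0$ if $v$ is unmatched. A matching is \emph{stable} if no matched agent prefers to be unmatched, and no worker and firm prefer each other to their assignments. Deferred acceptance produces a stable matching $\mu^W$ that is best for all workers, or a stable matching $\mu^F$ that is best for all firms, depending on which side proposes (Gale and Shapley, 1962).

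\medskip
\noindent\textbf{Condition S} (Selection): \textit{The observed matching $\hat\mu$ is stable. It may be selected in any way, possibly at random and as a function of all the shocks.}

\subsection{The large market limit}

For a positive array $\lambda$, let $\bar x(\lambda),\bar y(\lambda)$ be the positive solution of
\begin{equation}\label{eq:fix}
\frac1{\bar x_i}=1+\frac1n\sum_j\lambda_{ij}\bar y_j,\qquad
\frac1{\bar y_j}=1+\frac1n\sum_i\lambda_{ij}\bar x_i .
\end{equation}
It is unique by Lemma \ref{lem:fix}. Put $\pi_{ij}=\lambda_{ij}\bar x_i\bar y_j/n$. For $\lambda=w$, these are the equations of Dagsvik and Menzel. The numbers $\bar x_i$ and $\bar y_j$ approximate the probabilities of being unmatched, and $\pi_{ij}$ approximates the probability that $i$ and $j$ match.

For an array $\phi$, define $m_\lambda(\phi)=n^{-1}\sum_{i,j}\pi_{ij}\phi_{ij}$ and
\begin{equation}\label{eq:sigma}
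\sigma_\lambda(\phi,\phi)=\frac1n\min_{u,v}\Big\{\sum_{i,j}\pi_{ij}(\phi_{ij}-u_i-v_j)^2+\sum_i\bar x_iu_i^2+\sum_j\bar y_jv_j^2\Big\}.
\end{equation}
This is a quadratic form in $\phi$, and $\sigma_\lambda(\phi,\psi)$ denotes the associated symmetric bilinear form. It can be computed by a penalized regression on worker and firm effects.

\subsection{The law of the matching}

Define a probability distribution on all matchings by\footnote{This is the monomer-dimer model of Heilmann and Lieb (1972). See Alberici, Contucci, Fedele and Mingione (2016) for limit theorems in the homogeneous case.}
\[
G_\lambda(\mu)\propto\prod_{ij\in\mu}\frac{\lambda_{ij}}n .
\]
With $\bar x=\bar x(w)$ and $\bar y=\bar y(w)$, define
\begin{equation}\label{eq:tilt}
d_{ij}=a_{ij}\bar x_i+b_{ij}\bar y_j,\qquad \tilde w_{ij}=w_{ij}\,e^{-d_{ij}/\sqrt n}.
\end{equation}

\begin{theorem}\label{thm:law}
The law of $\mu^W$ and the law of $\mu^F$ are each within total variation distance $C(\log n)^2/\sqrt n$ of $G_{\tilde w}$.
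\end{theorem}

The correction has an informal explanation. The options open to worker $i$ have total logit weight close to $\sqrt n/\bar x_i$. If firm $j$ is added to them, she chooses it with probability close to
\[
\frac{a_{ij}}{\sqrt n/\bar x_i+a_{ij}}\approx\frac{a_{ij}\bar x_i}{\sqrt n}\,e^{-a_{ij}\bar x_i/\sqrt n}.
\]
The limit theory drops the term $a_{ij}$ from the denominator. The same happens on the firm's side, and $d_{ij}$ restores both terms.

The next result shows that selection plays little role.\footnote{In balanced markets without outside options, the expected number of stable matchings grows like $n\log n$ (Pittel, 1989).}

\begin{theorem}\label{thm:core}
The expected number of agents who have more than one stable partner is at most $C$. For every $r>0$, the probability that there are at least $r$ stable matchings is at most $C/r+2/n^2$.
\end{theorem}

\section{Econometric Inference}

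We now consider a sequence of markets with $n\to\infty$ and maintain Condition S.

\subsection{A central limit theorem}

The statistics of interest are
\[
\hat m(\phi)=\frac1n\sum_{ij\in\hat\mu}\phi_{ij}.
\]
They include matching frequencies between groups and cross moments of the partners' characteristics.

\begin{theorem}\label{thm:clt}
Let the arrays $\phi$ be uniformly bounded, and suppose that $\sigma_w(\phi,\phi)\to\sigma^2$. Then
\[
\sqrt n\,\big(\hat m(\phi)-m_w(\phi)\big)+\sigma_w(\phi,d)\to_d N(0,\sigma^2).
\]
\end{theorem}

\subsection{Estimation of the joint surplus}

\begin{assumption}\label{as:lin}
\textit{$U_{ij}+V_{ij}=z_{ij}'\theta_n$, where the observed vectors $z_{ij}\in\mathbf R^p$ and the parameters $\theta_n$ are uniformly bounded. The eigenvalues of $n^{-2}\sum_{i,j}z_{ij}z_{ij}'$ are bounded away from zero.}
\end{assumption}

Write $w_{ij}(\theta)=\exp(z_{ij}'\theta)$. Applying our notation coordinate by coordinate, define the vector $m(\theta)=m_{w(\theta)}(z)$ and the matrix $J(\theta)=\sigma_{w(\theta)}(z,z')$. Let $\hat\theta$ equate the limiting and observed moments:
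\[
m(\hat\theta)=\hat m(z).
\]

\begin{theorem}\label{thm:est}
Under Assumption \ref{as:lin}, $\hat\theta$ exists and is unique with probability tending to one, and $J(\hat\theta)-J(\theta_n)\to_p0$. With $\beta_n=J(\theta_n)^{-1}\sigma_w(z,d)$,
\[
J(\theta_n)^{1/2}\big(\sqrt n(\hat\theta-\theta_n)+\beta_n\big)\to_d N(0,I_p).
\]
\end{theorem}

To remove the bias, we need to know how the surplus is divided. For example, the worker may receive a known share, or each covariate may be assigned to one side.

\begin{assumption}\label{as:split}
\textit{$U_{ij}=U_{ij}(\theta_n)$ for known functions $U_{ij}(\cdot)$ that are bounded and Lipschitz on bounded sets, uniformly in $i,j,n$.}
\end{assumption}

The array $d$ and the vector $\beta_n$ are then the values at $\theta_n$ of known functions $d(\theta)$ and $\beta(\theta)$. Define
\[
\tilde\theta=\hat\theta+\beta(\hat\theta)/\sqrt n .
\]

\begin{theorem}\label{thm:eff}
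Suppose that Assumptions \ref{as:lin} and \ref{as:split} hold.
\begin{enumerate}
\item[(a)] $\sqrt n\,J(\hat\theta)^{1/2}(\tilde\theta-\theta_n)\to_d N(0,I_p)$.
\item[(b)] Suppose also that $\hat\mu=\mu^W$, $\theta_n=\theta_0$ and $J(\theta_0)\to J_0$. Let $P_\theta$ be the exact law of $\mu^W$. For every $h\in\mathbf R^p$,
\[
\log\frac{P_{\theta_0+h/\sqrt n}(\hat\mu)}{P_{\theta_0}(\hat\mu)}
=h'J_0\sqrt n(\tilde\theta-\theta_0)-\tfrac12h'J_0h+o_p(1).
\]
\end{enumerate}
\end{theorem}

Part (a) gives Wald intervals that are valid under every selection rule. Part (b) is local asymptotic normality. By the convolution theorem of H\'ajek (1970), the limit law of any regular estimator is $N(0,J_0^{-1})$ convolved with another law. Thus $\tilde\theta$ is efficient, although it uses neither simulation nor the exact likelihood.

\subsection{Unknown division of the surplus}

If the division rule is only known to lie in some family satisfying Assumption \ref{as:split}, the union of the corresponding Wald intervals is valid. Some restriction is needed, because a change in the division can be offset by a small change in the surplus.

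\begin{theorem}\label{thm:imp}
\begin{enumerate}
\item[(a)] Let $(U,V)$ and $(U^*,V^*)$ satisfy Assumption \ref{as:bound}, with $U+V=U^*+V^*$. Let $d$ and $d^*$ be their arrays in \eqref{eq:tilt}. Then the laws of $\mu^W$ in the markets
\[
(U,V)\qquad\text{and}\qquad\big(U^*+(d^*-d)/\sqrt n,\;V^*\big)
\]
are within total variation distance $C(\log n)^2/\sqrt n$.
\item[(b)] Let there be $n$ workers and $n$ firms, with $U_{ij}=U$ and $V_{ij}=V$. Suppose that an interval computed from $\mu^W$ covers $U+V$ with asymptotic probability at least $1-\alpha$ along every bounded sequence of values $(U,V)$. Then, at every fixed $(U,V)$ and for every $M$,
\[
\liminf_{n\to\infty}P\big(\text{the interval has length at least }M/\sqrt n\big)\ge1-2\alpha .
\]
\end{enumerate}
\end{theorem}

\section{A Small Numerical Illustration}

Consider the market of Theorem \ref{thm:imp}(b), with $z_{ij}=1$. If $\hat m$ is the fraction of workers who are matched, then $\hat\theta=\log(\hat m/(1-\hat m)^2)$. Equations \eqref{eq:fix} and \eqref{eq:sigma} give
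\[
\bar x+e^\theta\bar x^2=1,\qquad J=\frac{\bar x(1-\bar x)}{2-\bar x},\qquad \beta=(e^U+e^V)\bar x .
\]
The table sets $V=-U$, so that every row has $\theta=0$ and the same large market limit. It reports the limiting coverage of $\hat\theta\pm1.96/\sqrt{nJ}$, computed from Theorem \ref{thm:est}.

\begin{center}
\begin{tabular}{cccc}
\hline
$U$ & $\beta$ & bias in standard errors & coverage\\
\hline
0 & 1.24 & $-0.51$ & 0.920\\
1 & 1.91 & $-0.79$ & 0.876\\
2 & 4.65 & $-1.92$ & 0.515\\
3 & 12.44 & $-5.14$ & 0.001\\
\hline
\end{tabular}
\end{center}

\noindent The interval centred at $\tilde\theta$ has limiting coverage $0.95$ in every row.

\section{Conclusion}

The stable matching in a large logit market has an explicit approximate likelihood. This yields standard errors, a bias correction and an efficiency bound from a single market, and the resulting intervals do not depend on equilibrium selection.

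Our results require logit shocks and one-to-one matching. Menzel's law of large numbers covers a wider class of shocks with extreme value tails. We have not derived the distribution theory for that class or for many-to-one markets.

\section{Appendix A: The Limit Equations and the Product Law}

In this appendix $0<\lambda_{ij}\le K$, constants may depend on $K$, and $\|\cdot\|$ is the largest absolute entry. Products and exponentials of arrays are taken entry by entry. In all the proofs we may assume that $n$ exceeds a constant. The contraction argument in the first lemma is that of Menzel (2015).

\begin{lemma}\label{lem:fix}
\begin{enumerate}
\item[(a)] System \eqref{eq:fix} has a unique positive solution. If numbers in $(0,1]$ satisfy each equation of \eqref{eq:fix} up to an additive error $\delta$, they are within $(1+K)\delta$ of that solution.
\item[(b)] The solution is $C$-Lipschitz in $\log\lambda$ for the norm $\|\cdot\|$. We have $|\sigma_\lambda(\phi,\chi)|\le C\|\phi\|\|\chi\|$ and, for $\|\psi\|\le1$,
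\begin{align*}
m_{\lambda e^\psi}(\phi)&=m_\lambda(\phi)+\sigma_\lambda(\phi,\psi)+O(\|\phi\|\|\psi\|^2),\\
\sigma_{\lambda e^\psi}(\phi,\chi)&=\sigma_\lambda(\phi,\chi)+O(\|\phi\|\|\chi\|\|\psi\|).
\end{align*}
\item[(c)] $\sigma_\lambda(\phi,\phi)\ge c\,n^{-2}\sum_{i,j}\lambda_{ij}\phi_{ij}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the coordinates $\zeta=(\log\bar x,\log\bar y)\le0$, the system reads $\zeta=T(\zeta)$, where
\[
T_i(\zeta)=-\log\Big(1+\frac1n\sum_j\lambda_{ij}e^{\zeta_j}\Big)
\]
and $T_j$ is defined symmetrically. On this domain the absolute row sums of $\partial_\zeta T$ are at most $K/(1+K)$, so $T$ is a contraction. An approximate solution has $\|\zeta-T(\zeta)\|\le\delta$, because $\log$ is $1$-Lipschitz on $[1,\infty)$. It is therefore within $(1+K)\delta$ of the fixed point. Exponentiating does not increase this distance.

(b) Each coordinate of $-T$ is a log-sum-exp function of $(\zeta,\log\lambda)$. Its first two derivatives are therefore bounded by absolute constants as multilinear forms for $\|\cdot\|$. The inverse of $I-\partial_\zeta T$ has operator norm at most $1+K$. By implicit differentiation, the first two derivatives of the fixed point with respect to $\log\lambda$ are bounded by $C$. Since $n^{-1}\sum\pi_{ij}\le1$, those of $m_\lambda(\phi)$ are bounded by $C\|\phi\|$.

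It remains to identify the first derivative. Let $-u_i$ and $-v_j$ be the derivatives of $\log\bar x_i$ and $\log\bar y_j$ in direction $\psi$. Differentiating $\bar x_i+\sum_j\pi_{ij}=1$ and $\bar y_j+\sum_i\pi_{ij}=1$ gives
\[
\sum_j\pi_{ij}(\psi_{ij}-u_i-v_j)=\bar x_iu_i,\qquad
\sum_i\pi_{ij}(\psi_{ij}-u_i-v_j)=\bar y_jv_j .
\]
These are the first-order conditions of \eqref{eq:sigma} for $\psi$. Let $(u^\phi,v^\phi)$ be the minimizer for $\phi$. The derivative of $n\,m_\lambda(\phi)$ is $\sum\pi_{ij}\phi_{ij}(\psi_{ij}-u_i-v_j)$. By the first-order conditions, this equals
\[
\sum_{i,j}\pi_{ij}(\phi_{ij}-u^\phi_i-v^\phi_j)(\psi_{ij}-u_i-v_j)+\sum_i\bar x_iu^\phi_iu_i+\sum_j\bar y_jv^\phi_jv_j
=n\sigma_\lambda(\phi,\psi).
\]

(c) Multiply $\phi_{ij}^2\le3[(\phi_{ij}-u_i-v_j)^2+u_i^2+v_j^2]$ by $\pi_{ij}$ and sum. Then use $\sum_j\pi_{ij}\le K\bar x_i$, $\sum_i\pi_{ij}\le K\bar y_j$ and $\pi_{ij}\ge\lambda_{ij}/(n(1+K)^2)$.
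\end{proof}

Call a function $F$ of a matching \emph{$\ell$-Lipschitz} if adding one pair changes it by at most $\ell$. For a set $S$ of agents, let $G_S$ be the law $G_\lambda$ of the submarket $S$, with expectation $\E_S$. Given that $v$ is unmatched, the matching has law $G_{S-v}$. Given that $v$ is matched to $u$, the rest has law $G_{S-v-u}$. Writing $\lambda_{uv}$ for the weight of this pair, the product form gives the recursion of Heilmann and Lieb (1972):
\begin{equation}\label{eq:HL}
G_S(uv\in\mu)=\frac{\lambda_{uv}}n\,G_S(v\text{ unmatched})\,G_{S-v}(u\text{ unmatched}).
\end{equation}
Summing over $u$ shows that $v$ is matched with probability at most $K/(1+K)$.

\begin{lemma}\label{lem:lip}
Let $F$ be $\ell$-Lipschitz.
\begin{enumerate}
\item[(a)] $|\E_SF-\E_{S-v}F|\le K\ell$ for every $S$ and $v\in S$.
\item[(b)] The probability law proportional to $e^FG_\lambda$ is within total variation distance $C\sqrt n\,\ell$ of $G_\lambda$.
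\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use induction on $|S|$. Given that $v$ is unmatched, the mean of $F$ is $\E_{S-v}F$. Given that $v$ is matched to $u$, it is within $\ell$ of $\E_{S-v-u}F$, and hence within $(1+K)\ell$ of $\E_{S-v}F$. The second case has probability at most $K/(1+K)$.

(b) Reveal the workers' partners one at a time. At each step the unrevealed part has law $G_S$ for some $S$. By the proof of (a), the next conditional mean of $F$ lies in an interval of length $2(1+K)\ell$ determined by the past. Hoeffding's lemma gives
\[
\E e^{2(F-\E F)}\le\exp\big(2n(1+K)^2\ell^2\big).
\]
Since $\E e^F\ge e^{\E F}$, the chi-squared divergence $\E e^{2F}/(\E e^F)^2-1$ is at most $\exp(2n(1+K)^2\ell^2)-1$. Total variation distance is at most the square root of this divergence, and is also at most one.
\end{proof}

\begin{lemma}\label{lem:mgf}
For $\|\phi\|\le B$, with a constant that may also depend on $B$,
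\[
\log\E_{G_\lambda}\exp\Big(\frac1{\sqrt n}\sum_{ij\in\mu}\phi_{ij}\Big)
=\sqrt n\,m_\lambda(\phi)+\tfrac12\sigma_\lambda(\phi,\phi)+O(n^{-1/2}).
\]
\end{lemma}

\begin{proof}
Let $R_v=G_\lambda(v\text{ unmatched})$. For fixed $i$, the function
\[
\frac1n\sum_j\phi_{ij}\lambda_{ij}1\{j\text{ unmatched}\}
\]
is $BK/n$-Lipschitz. By \eqref{eq:HL} and Lemma \ref{lem:lip}(a),
\begin{equation}\label{eq:cav}
\sum_j\phi_{ij}G_\lambda(ij\in\mu)=R_i\Big(\frac1n\sum_j\phi_{ij}\lambda_{ij}R_j+O(1/n)\Big).
\end{equation}
Taking $\phi=1$ gives $1/R_i=1+n^{-1}\sum_j\lambda_{ij}R_j+O(1/n)$, and the same holds for firms. By Lemma \ref{lem:fix}(a), $R$ is within $O(1/n)$ of $(\bar x(\lambda),\bar y(\lambda))$. Summing \eqref{eq:cav} over $i$ now gives
\[
\E_{G_\lambda}\sum_{ij\in\mu}\phi_{ij}=n\,m_\lambda(\phi)+O(1).
\]
Apply this with $\lambda e^{s\phi}$ in place of $\lambda$. For $0\le s\le n^{-1/2}$, the derivative of $\log\E_{G_\lambda}\exp(s\sum_{ij\in\mu}\phi_{ij})$ is
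\[
n\,m_{\lambda e^{s\phi}}(\phi)+O(1)=n\,m_\lambda(\phi)+ns\,\sigma_\lambda(\phi,\phi)+O(1),
\]
by Lemma \ref{lem:fix}(b). Integrate over $s$.
\end{proof}

\section{Appendix B: The Law of the Stable Matching}

\subsection{Worker optimality}

Let $\mu$ be stable. For a firm $j$, let $S_j$ be the set of workers who strictly prefer $j$ to their assignment. For a matched firm $j$, let $\nu(j)$ be its favourite element of $S_j\cup\{0\}$. Form a directed graph on the matched firms, with an arc $j\to k$ when $\nu(j)=\mu(k)$. Its cycles are the exposed rotations of Irving and Leather (1986). We include a proof of the standard fact that we need.

\begin{lemma}\label{lem:rot}
Assigning $\nu(j)$ to each firm $j$ on a cycle gives a stable matching in which the workers who move are strictly better off. The graph has no cycle if and only if $\mu=\mu^W$.
\end{lemma}

\begin{proof}
The workers who move gain by the definition of $S_j$, and every new partner is acceptable. Suppose that $(i,j)$ blocks the new matching. Then $i\in S_j$. If $j$ is off the cycle, the pair also blocks $\mu$. If $j$ is on the cycle, it prefers $i$ to $\nu(j)$. Both are impossible, so the new matching is stable. In particular, the graph of $\mu^W$ has no cycle.

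Now let $\mu\ne\mu^W$. All stable matchings leave the same agents unmatched (McVitie and Wilson, 1970). Let $E$ be the nonempty set of firms whose partners in $\mu$ and $\mu^W$ differ. For $j\in E$, the worker $\mu^W(j)$ lies in $S_j$ and is acceptable to $j$. Hence $i=\nu(j)$ is a worker whom $j$ likes at least as much as $\mu^W(j)$. If $\mu(i)=\mu^W(i)$, then $i\neq\mu^W(j)$ and $(i,j)$ blocks $\mu^W$. So $\mu(i)\in E$. Every firm in $E$ has an arc into $E$, and there is a cycle.
\end{proof}

\subsection{An exact formula}

Apply the decreasing map $u\mapsto\sqrt n\,e^{-u}$ to all utilities. We obtain independent exponential variables $X_{ij}$, $Y_{ij}$, $X_{i0}$ and $Y_{0j}$ with rates $a_{ij}/\sqrt n$, $b_{ij}/\sqrt n$, $1$ and $1$. Smaller values are preferred. The \emph{thresholds} of a matching $\mu$ are $x_i=X_{i\mu(i)}$ and $y_j=Y_{\mu(j)j}$. Put $K=e^{2\bar u}$ and
\[
p_{ij}=1-e^{-a_{ij}x_i/\sqrt n},\qquad q_{ij}=1-e^{-b_{ij}y_j/\sqrt n}.
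\]

Given the thresholds, stability requires that the outside variable of each matched agent exceed that agent's threshold. It also requires that no pair $ij\notin\mu$ have both $X_{ij}<x_i$ and $Y_{ij}<y_j$. These conditions involve disjoint sets of variables. The density of the thresholds on the event that $\mu$ is stable is therefore
\begin{equation}\label{eq:f}
f_\mu(x,y)=e^{-\sum_ix_i-\sum_jy_j}\prod_{ij\in\mu}\frac{w_{ij}}n(1-p_{ij})(1-q_{ij})\prod_{ij\notin\mu}(1-p_{ij}q_{ij}).
\end{equation}

Condition on the stability of $\mu$ and on $(x,y)$. The choices $\nu(j)$ are independent across matched firms, because $\nu(j)$ depends only on $Y_{0j}$ and the pairs $(X_{ij},Y_{ij})$, $i\in\mathcal W$. The law of $\nu(j)$ depends only on $x$, $y_j$ and $\mu(j)$. Workers $i\ne\mu(j)$ belong to $S_j$ independently, with probabilities
\begin{equation}\label{eq:S}
\frac{p_{ij}(1-q_{ij})}{1-p_{ij}q_{ij}}\le\frac{a_{ij}x_i}{\sqrt n}.
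\end{equation}
Given $S_j$, the excesses $Y_{ij}-y_j$ for $i\in S_j\cup\{0\}$ are independent exponentials with their original rates. With $B_j=\sum_{i\in S_j}b_{ij}/\sqrt n$, it follows that
\begin{equation}\label{eq:nu}
P(\nu(j)=i\mid S_j)=\frac{1\{i\in S_j\}\,b_{ij}/\sqrt n}{1+B_j},\qquad
P(\nu(j)=0\mid S_j)=\frac1{1+B_j}.
\end{equation}

Let $\Pi=\Pi_\mu(x,y)$ be the matrix of conditional probabilities of the arcs $j\to k$. Distinct cycles can occur together only if they are disjoint, and disjoint cycles occur independently. Inclusion-exclusion over cycles thus gives the Leibniz expansion of a determinant: the conditional probability of no cycle is
\[
D_\mu(x,y)=\det(I-\Pi).
\]

Let $L=3\log n$, and let $\mathcal B$ be the set where all thresholds lie in $[0,L]$. By Lemma \ref{lem:rot},
\begin{equation}\label{eq:Psi}
\Psi(\mu):=\int_{\mathcal B}f_\mu D_\mu=P(\mu^W=\mu\text{ and its thresholds lie in }\mathcal B).
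\end{equation}
Let $\Omega$ be the event that all $X_{i0}$ and $Y_{0j}$ are at most $L$. Then $P(\Omega^c)\le2/n^2$. On $\Omega$, the thresholds of every stable matching lie in $\mathcal B$.

\subsection{Two estimates}

\begin{lemma}\label{lem:det}
Let $\tau=1+Kn^{-1}\sum_ix_i$.
\begin{enumerate}
\item[(a)] $D_\mu\ge\tau^{-\tau}$, and the conditional expected number of firms on cycles is at most $\tau^2$.
\item[(b)] Let worker $i$ and firm $j$ be unmatched in $\mu$, and let $(x,y)\in\mathcal B$. Then $D_{\mu+ij}/D_\mu=1+O(L^2/n)$. Moreover, $D_\mu$ does not depend on $y_j$, and $\log D_\mu$ varies by $O(L^3/n)$ as $x_i$ ranges over $[0,L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:S} and \eqref{eq:nu}, each entry in column $k$ of $\Pi$ is at most $Kx_{\mu(k)}/n$. By Jensen's inequality, $P(\nu(k)=0)\ge1/(1+\E B_k)\ge1/\tau$. Each row of $\Pi$ therefore sums to at most $1-1/\tau$. For $r\ge1$, we obtain
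\begin{equation}\label{eq:tr}
(\Pi^r)_{kk}\le\Big(1-\frac1\tau\Big)^{r-1}\frac{Kx_{\mu(k)}}n,\qquad
\tr\Pi^r\le\tau\Big(1-\frac1\tau\Big)^r .
\end{equation}
Hence $-\log D_\mu=\sum_{r\ge1}\tr\Pi^r/r\le\tau\log\tau$. The probability that $k$ lies on a cycle of length $r$ is at most $(\Pi^r)_{kk}$, and $\sum_{r\ge1}\tr\Pi^r\le\tau^2$. This proves (a).

For (b), note that $\tau\le1+KL$ on $\mathcal B$. The matrix $\Pi_\mu$ is obtained from $\Pi_{\mu+ij}$ by deleting row and column $j$. By Cramer's rule and \eqref{eq:tr},
\[
1\le\frac{D_\mu}{D_{\mu+ij}}=1+\sum_{r\ge1}(\Pi_{\mu+ij}^r)_{jj}\le1+\frac{\tau KL}n .
\]
The threshold $y_j$ does not enter $\Pi_\mu$, since $j$ is unmatched.

Finally, let $\Pi_0$ be the value of $\Pi_\mu$ at $x_i=0$. Worker $i$ joins $S_k$ with probability at most $a_{ik}L/\sqrt n$, independently of the others. If she does, the other probabilities in \eqref{eq:nu} are multiplied by a factor between $1-b_{ik}/\sqrt n$ and $1$. She is unmatched, so choosing her creates no arc. Thus $(1-KL/n)\Pi_0\le\Pi_\mu\le\Pi_0$ entry by entry, and
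\[
0\le\log\frac{\det(I-\Pi_\mu)}{\det(I-\Pi_0)}\le\sum_{r\ge1}\frac{1-(1-KL/n)^r}r\tr\Pi_0^r\le\frac{KL}n(1+KL)^2 .\qedhere
\]
\end{proof}

Let $Q_\mu$ and $Q^*_\mu$ be the probability laws on $\mathcal B$ with densities proportional to $f_\mu$ and $f_\mu D_\mu$. The next lemma holds uniformly over all matchings, including very unlikely ones.

\begin{lemma}\label{lem:thr}
For every matching $\mu$:
\begin{enumerate}
\item[(a)] $Q_\mu(\sum_ix_i>3n)\le C/n$.
\item[(b)] If $i$ and $j$ are unmatched in $\mu$, then
\[
\E_{Q^*_\mu}x_i=\bar x_i+O(L^2/\sqrt n),\qquad \E_{Q^*_\mu}y_j=\bar y_j+O(L^2/\sqrt n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s_i=1+n^{-1}\sum_jw_{ij}y_j$ and $t_j=1+n^{-1}\sum_iw_{ij}x_i$. By \eqref{eq:f}, under $Q_\mu$ and given $y$, the $x_i$ are independent. Their densities on $[0,L]$ are proportional to $e^{-g_i}$, where
\[
g_i(x_i)=x_i+\sum_{j:\,ij\in\mu}\frac{a_{ij}x_i}{\sqrt n}-\sum_{j:\,ij\notin\mu}\log(1-p_{ij}q_{ij}).
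\]
On $\mathcal B$ we have $-\log(1-p_{ij}q_{ij})=n^{-1}w_{ij}x_iy_j(1+O(L/\sqrt n))$. The first sum has at most one term, the second omits at most one, and $s_i\ge1$. Hence
\[
(1-\epsilon)s_ix_i\le g_i(x_i)\le(1+\epsilon)s_ix_i,\qquad \epsilon=CL/\sqrt n .
\]
Insert these bounds in the integrals of $x_ie^{-g_i}$ and $e^{-g_i}$ over $[0,L]$. For the upper bounds, extend the range to infinity. For the lower bounds, truncation at $L$ causes a relative loss of at most $(1+L)e^{-L}$. This gives
\begin{equation}\label{eq:mean}
\E_{Q_\mu}[x_i\mid y]=\frac1{s_i}+O(L/\sqrt n),\qquad
\E_{Q_\mu}[y_j\mid x]=\frac1{t_j}+O(L/\sqrt n),
\end{equation}
where the second statement follows by symmetry.

Given $y$, the variable $t_j-1$ is a sum of at most $n$ independent terms in $[0,KL/n]$. By Hoeffding's inequality, it differs from its conditional mean by more than $L^2/\sqrt n$ with probability at most $2e^{-2L^2/K^2}$. The same reasoning applies to $n^{-1}\sum_ix_i$ given $y$, and to each $s_i$ given $x$. Outside a set $\mathcal N$ with $Q_\mu(\mathcal N)\le Cne^{-cL^2}$, we therefore have $\sum_ix_i\le3n$ and, for all workers and firms,
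\[
t_j=1+\frac1n\sum_i\frac{w_{ij}}{s_i}+O(L^2/\sqrt n),\qquad
s_i=1+\frac1n\sum_j\frac{w_{ij}}{t_j}+O(L^2/\sqrt n).
\]
This proves (a). By Lemma \ref{lem:fix}(a), outside $\mathcal N$,
\begin{equation}\label{eq:st}
1/s_i=\bar x_i+O(L^2/\sqrt n),\qquad 1/t_j=\bar y_j+O(L^2/\sqrt n).
\end{equation}

We now pass to $Q^*_\mu$. Lemma \ref{lem:det}(a) gives $e^{-CL\log L}\le D_\mu\le1$ on $\mathcal B$, so
\[
Q^*_\mu(\mathcal N)\le Cne^{-cL^2+CL\log L}=O(1/n).
\]
Let $i$ and $j$ be unmatched. By Lemma \ref{lem:det}(b), the conditional density of $x_i$ given all other thresholds changes by a factor $1+O(L^3/n)$ when $Q_\mu$ is replaced by $Q^*_\mu$. That of $y_j$ does not change. Their conditional means are therefore still given by the right-hand sides of \eqref{eq:mean}. Take expectations, using \eqref{eq:st} outside $\mathcal N$ and $s_i,t_j\ge1$ on $\mathcal N$.
\end{proof}

\subsection{Proofs of the main theorems}

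\begin{proof}[Proof of Theorem \ref{thm:law}]
Let $i$ and $j$ be unmatched in $\mu$. By \eqref{eq:f}, uniformly on $\mathcal B$,
\[
\frac{f_{\mu+ij}}{f_\mu}=\frac{w_{ij}}n\,\frac{(1-p_{ij})(1-q_{ij})}{1-p_{ij}q_{ij}}
=\frac{w_{ij}}n\Big(1-\frac{a_{ij}x_i+b_{ij}y_j}{\sqrt n}+O(L^2/n)\Big).
\]
Lemmas \ref{lem:det}(b) and \ref{lem:thr}(b) give
\begin{align*}
\frac{\Psi(\mu+ij)}{\Psi(\mu)}
&=\E_{Q^*_\mu}\Big[\frac{f_{\mu+ij}}{f_\mu}\,\frac{D_{\mu+ij}}{D_\mu}\Big]\\
&=\frac{w_{ij}}n\Big(1-\frac{d_{ij}}{\sqrt n}+O(L^2/n)\Big)
=\frac{\tilde w_{ij}}n\,e^{O(L^2/n)}.
\end{align*}
The corresponding ratio for $G_{\tilde w}$ is exactly $\tilde w_{ij}/n$. Hence $F=\log(\Psi/G_{\tilde w})$ is $CL^2/n$-Lipschitz. By Lemma \ref{lem:lip}(b), the normalization of $\Psi$ is within $CL^2/\sqrt n$ of $G_{\tilde w}$. By \eqref{eq:Psi}, that normalization is the law of $\mu^W$ conditional on an event of probability at least $1-2/n^2$. This proves the claim for $\mu^W$. Exchanging workers and firms leaves $G_{\tilde w}$ unchanged and gives the claim for $\mu^F$.
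\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
By Lemma \ref{lem:thr}(a), $\tau\le1+3K$ with $Q_\mu$-probability $1-O(1/n)$, while $\tau\le1+KL$ throughout $\mathcal B$. Hence $\E_{Q_\mu}\tau^2\le C$, and Lemma \ref{lem:det}(a) gives $\E_{Q_\mu}D_\mu\ge c$. Therefore
\[
\sum_\mu\int_{\mathcal B}f_\mu\le\sum_\mu\int_{\mathcal B}f_\mu\tau^2\le C\sum_\mu\Psi(\mu)\le C .
\]
The first sum bounds the expectation of the number of stable matchings times $1_\Omega$. Markov's inequality gives the second claim.

Let $N$ count the pairs consisting of a stable matching and a firm on one of its cycles. By Lemma \ref{lem:det}(a), the second sum bounds $\E[N1_\Omega]$. By Lemma \ref{lem:rot}, repeated elimination of cycles leads from any stable matching to $\mu^W$ through stable matchings. An agent with two stable partners must change partner at a step of some such sequence. Each cycle moves equally many workers and firms, so there are at most $2N$ such agents. Their expected number is at most $2\E[N1_\Omega]+2nP(\Omega^c)\le C$.
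\end{proof}

\section{Appendix C: Estimation and Inference}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Suppose first that the matching has law $G_{\tilde w}$. The array $d$ is bounded, so Lemma \ref{lem:fix}(b) gives
\begin{equation}\label{eq:shift}
\sqrt n\,m_{\tilde w}(\phi)=\sqrt n\,m_w(\phi)-\sigma_w(\phi,d)+O(n^{-1/2})
\end{equation}
and $\sigma_{\tilde w}(\phi,\phi)\to\sigma^2$. By Lemma \ref{lem:mgf} applied to $t\phi$, the moment generating function of the statistic in the theorem converges to $e^{t^2\sigma^2/2}$ for every real $t$. This gives the normal limit. Theorem \ref{thm:law} transfers it to $\mu^W$. By Theorem \ref{thm:core}, replacing $\mu^W$ with $\hat\mu$ changes $\sqrt n\,\hat m(\phi)$ by $O_p(n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
By Lemma \ref{lem:fix}, the Jacobian of $m(\theta)$ is $J(\theta)$. This matrix is symmetric and positive definite, so $m$ is the gradient of a strictly convex function $\Lambda$. On the unit ball around $\theta_n$, $J$ is $C$-Lipschitz and its eigenvalues lie in $[c,C]$.

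Apply Theorem \ref{thm:clt} to linear combinations of the coordinates of $z$, along subsequences on which $J(\theta_n)$ converges. This shows that
\[
\Delta_n:=\sqrt n\big(\hat m(z)-m(\theta_n)\big)+\sigma_w(z,d)
\]
satisfies $J(\theta_n)^{-1/2}\Delta_n\to_dN(0,I_p)$. In particular, $\hat m(z)-m(\theta_n)=O_p(n^{-1/2})$.

With probability tending to one, $\Lambda(\theta)-\theta'\hat m(z)$ is thus larger everywhere on the boundary of the unit ball than at its centre. It then has a unique minimizer $\hat\theta$, and strong convexity gives $\hat\theta-\theta_n=O_p(n^{-1/2})$. A Taylor expansion of $m$ yields
\begin{equation}\label{eq:lin}
\sqrt n(\hat\theta-\theta_n)+\beta_n=J(\theta_n)^{-1}\Delta_n+o_p(1).
\end{equation}
Consistency of $J(\hat\theta)$ follows from the Lipschitz bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
By Assumption \ref{as:split} and Lemma \ref{lem:fix}, $d(\theta)$ and $\beta(\theta)$ are $C$-Lipschitz near $\theta_n$. Hence \eqref{eq:lin} gives $\sqrt n(\tilde\theta-\theta_n)=J(\theta_n)^{-1}\Delta_n+o_p(1)$, which proves (a).

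For (b), let $G^h$ be the law $G_{\tilde w}$ at $\theta_0+h/\sqrt n$. Its weights are those of $G^0$ multiplied by $e^{\phi/\sqrt n}$, where
\[
\phi=h'z-d(\theta_0+h/\sqrt n)+d(\theta_0)=h'z+\chi/\sqrt n
\]
for a bounded array $\chi$. With $\tilde w$ evaluated at $\theta_0$, Lemma \ref{lem:mgf} gives
\[
\log\frac{G^h(\hat\mu)}{G^0(\hat\mu)}=\sqrt n\big(\hat m(\phi)-m_{\tilde w}(\phi)\big)-\tfrac12\sigma_{\tilde w}(\phi,\phi)+o(1).
\]
Under $G^0$, the same lemma shows that $\hat m(\chi)-m_{\tilde w}(\chi)=o_p(1)$. By \eqref{eq:shift}, the log ratio is therefore $h'\Delta_n-\frac12h'J_0h+o_p(1)$, with $\Delta_n\to_dN(0,J_0)$. By Le Cam's first lemma, $G^0$ and $G^h$ are mutually contiguous.

Theorem \ref{thm:law} implies that $P_{\theta_0}/G^0\to1$ in $G^0$-probability and $P_{\theta_0+h/\sqrt n}/G^h\to1$ in $G^h$-probability. By contiguity, both limits hold in $G^0$-probability. The exact log likelihood ratio thus has the same expansion under $G^0$. It has this expansion under $P_{\theta_0}$ as well, since $\TV(P_{\theta_0},G^0)\to0$.
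\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imp}]
(a) The second market has weights $we^{(d^*-d)/\sqrt n}$. By Lemma \ref{lem:fix}(b), its array in \eqref{eq:tilt} is $d^*+O(n^{-1/2})$. Its corrected weights are therefore $\tilde w_{ij}e^{O(1/n)}$. By Lemma \ref{lem:lip}(b), the two product laws are within $C/\sqrt n$ of each other. Apply Theorem \ref{thm:law} to both markets.

(b) In this market $d=(e^U+e^V)\bar x$, where $\bar x>0$ depends only on $\theta=U+V$. Choose $U^*$ so large that $d^*-d\ge M$ when $V^*=\theta-U^*$. In the second market of (a), the interval covers $\theta+(d^*-d)/\sqrt n$ with asymptotic probability at least $1-\alpha$. By (a), it does so in the market $(U,V)$ as well. In that market it also covers $\theta$ with asymptotic probability at least $1-\alpha$. It thus contains both points with asymptotic probability at least $1-2\alpha$.
\end{proof}

\section*{References}
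\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}}
\item Agarwal, N. and Somaini, P. (2018), Demand analysis using strategic reports: An application to a school choice mechanism, \emph{Econometrica} 86, 391--444.
\item Alberici, D., Contucci, P., Fedele, M. and Mingione, E. (2016), Limit theorems for monomer-dimer mean-field models with attractive potential, \emph{Communications in Mathematical Physics} 346. arXiv:1506.04241.
\item Ashlagi, I., Braverman, M. and Zhao, G. (2023), Welfare distribution in two-sided random matching markets, arXiv:2302.08599.
\item Ashlagi, I., Kanoria, Y. and Leshno, J. (2017), Unbalanced random matching markets: The stark effect of competition, \emph{Journal of Political Economy} 125, 69--98.
\item Dagsvik, J. (2000), Aggregation in matching markets, \emph{International Economic Review} 41, 27--57.
\item Diamond, W. and Agarwal, N. (2017), Latent indices in assortative matching models, \emph{Quantitative Economics} 8, 685--728.
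\item Ederer, T. (2022), Two-sided matching without transfers: A unifying empirical framework, Toulouse School of Economics Working Paper 1340.
\item Gale, D. and Shapley, L. (1962), College admissions and the stability of marriage, \emph{American Mathematical Monthly} 69, 9--15.
\item H\'ajek, J. (1970), A characterization of limiting distributions of regular estimates, \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete} 14, 323--330.
\item Heilmann, O. and Lieb, E. (1972), Theory of monomer-dimer systems, \emph{Communications in Mathematical Physics} 25, 190--232.
\item Immorlica, N. and Mahdian, M. (2005), Marriage, honesty, and stability, \emph{Proceedings of the 16th ACM-SIAM Symposium on Discrete Algorithms}, 53--62.
\item Irving, R. and Leather, P. (1986), The complexity of counting stable marriages, \emph{SIAM Journal on Computing} 15, 655--667.
\item Kim, T., Schwartz, J., Song, K. and Whang, Y.-J. (2019), Monte Carlo inference on two-sided matching models, \emph{Econometrics} 7, 16.
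\item Knuth, D. (1976), \emph{Mariages stables}, Les Presses de l'Universit\'e de Montr\'eal.
\item Liebenau, A. and Wormald, N. (2024), Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph, \emph{Journal of the European Mathematical Society} 26, 1--40.
\item Logan, J., Hoff, P. and Newton, M. (2008), Two-sided estimation of mate preferences for similarities in age, education, and religion, \emph{Journal of the American Statistical Association} 103, 559--569.
\item Mauras, S. (2020), Two-sided random matching markets: Ex-ante equivalence of the deferred acceptance procedures, \emph{Proceedings of the 21st ACM Conference on Economics and Computation}. arXiv:2005.08584.
\item McVitie, D. and Wilson, L. (1970), Stable marriage assignment for unequal sets, \emph{BIT} 10, 295--309.
\item Menzel, K. (2015), Large matching markets as two-sided demand systems, \emph{Econometrica} 83, 897--941.
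\item Mertens, S. (2015), Small random instances of the stable roommates problem, \emph{Journal of Statistical Mechanics}, P06034.
\item P\k{e}ski, M. (2017), Large roommate problem with non-transferable random utility, \emph{Journal of Economic Theory} 168, 432--471.
\item Pittel, B. (1989), The average number of stable matchings, \emph{SIAM Journal on Discrete Mathematics} 2, 530--549.
\item Schwartz, J. and Song, K. (2021), The law of large numbers for large stable matchings, arXiv:2101.00399.
\end{list}

\end{document}
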